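\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Ram}{\mathrm{Ram}}
\newcommand{\En}{\mathcal E}
\newcommand{\hh}[1]{\widehat h_{#1}}
\newcommand{\Lb}{\overline L}
\newcommand{\Hb}{\overline H}
\newcommand{\Mb}{\overline M}

\title[An absolute height gap for abelian functions]{An absolute height gap for abelian functions at torsion points}
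\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a rational function on an abelian variety over $\Qbar$ takes, at torsion points, only finitely many values of Weil height below $10^{-7}$. The threshold is independent of the function, of the abelian variety and of its dimension. For algebraic functions of degree $D$ it becomes $10^{-7}/D$, which is the correct order in $D$. A similar statement holds for the canonical height of every rational map of degree at least $2$ that is not a Latt\`es map. This solves Lehmer's problem for the hypersurfaces of $A\times\P^1$ that dominate both factors, and proves David's conjecture on torsion fields for the values of any fixed function. The full conjecture of David remains open.

The proof applies the arithmetic Hodge index theorem to a test function built from the size of the derivative.
\end{abstract}
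\maketitle

\section{Introduction and statements}\label{sec:intro}
This paper gives a lower bound for the height of the values of abelian functions at torsion points. These numbers generate the torsion fields $K(A_{\tors})$, where $A$ is an abelian variety over a number field $K$. A conjecture of David, recalled in the introduction of \cite{CPT26}, predicts that the positive heights in such a field are bounded away from zero.

We first set up the notation. Let $h$ be the absolute logarithmic Weil height. For $f\in\Qbar(z)$ of degree at least $2$, let $\hh f$ be the canonical height of $f$ on $\P^1(\Qbar)$, so that $h=\hh{z^2}$. The map $f$ is a \emph{Latt\`es map} if it is the quotient of a self-map of an elliptic curve by a finite morphism to $\P^1$.

\begin{definition}
Let $A$ be an abelian variety over $\Qbar$, let $D\geq1$, and let $\mathbf s=(s_0,\ldots,s_D)$ be global sections of a line bundle on $A$. We denote by $\Sigma(\mathbf s)$ the set of $[z_0:z_1]\in\P^1(\Qbar)$ such that
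\[
 \sum_{i=0}^D s_i(Q)\,z_0^{D-i}z_1^i=0
\]
for some $Q\in A_{\tors}$ at which the $s_i$ do not all vanish.
\end{definition}

For $D=1$ these are the values of a rational function at torsion points. In general they have degree at most $D$ over $K(A_{\tors})$, where $K$ is a field of definition of $A$ and $\mathbf s$. Our main theorem is the following.

\begin{theorem}\label{thm:main}
For all $A$, $D$ and $\mathbf s$, the set
\[
 \{z\in\Sigma(\mathbf s):h(z)<10^{-7}/D\}
\]
is finite. More generally, let $f\in\Qbar(z)$ have degree at least $2$ and not be a Latt\`es map. There is $c_f>0$, depending only on $f$, such that
\[
 \{z\in\Sigma(\mathbf s):\hh f(z)<c_f/D\}
\]
is finite for all $A$, $D$ and $\mathbf s$.
\end{theorem}

The order $1/D$ cannot be improved: on a fixed elliptic curve, the $D$-th roots of the numbers $x(Q)$ have height $O(1/D)$. Latt\`es maps must be excluded, because the images of torsion points have canonical height zero for them.

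Every element of $K(A_{\tors})$ is a value of some rational function at a torsion point of a power of $A$. However, the finite set in Theorem~\ref{thm:main} depends on the function, so the theorem does \emph{not} prove David's conjecture. It shows that a counterexample cannot consist of values of finitely many functions.

Theorem~\ref{thm:main} comes from a Lehmer inequality. Let $A$ have dimension $g\geq1$, and let $\Lb$ be a symmetric ample line bundle on $A$ with its canonical adelic metric. Let $\Hb$ be $\mathcal O_{\P^1}(1)$ with the canonical metric of $f$. For a hypersurface $Y\subset A\times\P^1$, put
\begin{equation}\label{eq:mahler}
 m_f(Y)=\frac{\Lb^{\,g}\cdot\Hb\cdot Y}{L^g\cdot A}.
\end{equation}
If $A$ is replaced by a compactified torus and $f=z^2$, the same formula gives the logarithmic Mahler measure of an equation of $Y$.

\begin{theorem}\label{thm:lehmer}
Let $f\in\Qbar(z)$ have degree at least $2$ and not be a Latt\`es map. There is $c_f>0$ such that
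\[
 m_f(Y)>c_f
\]
for every $(A,L)$ and every irreducible hypersurface $Y\subset A\times\P^1$ over $\Qbar$ dominating both factors. For $f=z^2$ one can take $c_f=10^{-7}$.
\end{theorem}

On an elliptic curve we can also count the exceptions, with no dependence on the coefficients of the function.

\begin{theorem}\label{thm:count}
Let $E$ be an elliptic curve over $\Qbar$. There is $C_E>0$ such that, for every nonconstant $R\in\Qbar(E)$ of degree $n$,
\[
 \#\{Q\in E_{\tors}:h(R(Q))<10^{-8}\}\leq C_E\,n\log n.
\]
\end{theorem}

The functions $x\circ[m]$ show that this is sharp up to the logarithm. Applying the theorem to the conjugates of one point gives a bound without exceptions.

\begin{corollary}\label{cor:field}
Let $F$ be any number field over which $E$ is defined, let $Q\in E_{\tors}$, and let $R\in F(E)$ be nonconstant of degree $n$. If $[F(Q):F]>C_E\,n\log n$, then $h(R(Q))\geq10^{-8}$.
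\end{corollary}

By Riemann--Roch, every element of $F(Q)\setminus F$ is a value $R(Q)$ with $n\leq[F(Q):F]+1$. The range of degrees covered by Corollary~\ref{cor:field} is therefore short of the full range by a logarithmic factor.

Amoroso--Dvornicich \cite{AD00} and Amoroso--Zannier \cite{AZ00} proved that the positive heights in the maximal abelian extension of a number field are bounded away from zero. This gives David's conjecture for CM abelian varieties. The uniform version \cite{AZ10} has a constant that tends to zero with the degree of the base field.

Habegger \cite{Hab13} proved the conjecture for elliptic curves over $\Q$, using a prime of supersingular reduction. For later work on fields cut out by Galois representations, see \cite{CPT26} and the survey \cite{Ter26}. Our results need no hypothesis on the reduction of $A$ or on its Galois representations.

For a single $Y$ and the Weil height, the positivity of $m_f(Y)$ is a form of the Bogomolov conjecture for $A\times\mathbb G_m$, proved by Chambert-Loir \cite{CL00} and David--Philippon \cite{DP00}. The uniform results of Han--Luo--Yu \cite{HLY26} on semiabelian varieties have constants depending on the dimension and on the degree of the subvariety. DeMarco--Krieger--Ye \cite{DKY20} obtained a uniform lower bound for the pairing between the Latt\`es heights of two Legendre curves. We know of no earlier lower bound for $m_f(Y)$ that is independent of the degree of $Y$ and of $A$.

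\subsection*{Structure of the proof}
Suppose that $\Sigma(\mathbf s)$ has infinitely many points $z$ of small height. By the Manin--Mumford theorem, after shrinking $A$ the pairs $(Q,z)$ are dense in a hypersurface $Y$. Zhang's inequality then shows that $m_f(Y)$ is small. So the work lies in Theorem~\ref{thm:lehmer}.

At a complex place, $Y$ carries two probability measures. One comes from the Haar measure of $A$ and the other from the equilibrium measure of $f$. Comparing two such measures is the idea behind the proofs of the Bogomolov conjecture by Ullmo \cite{Ull98} and Zhang \cite{Zha98}. The Hodge index theorem bounds the energy of their difference in terms of $m_f(Y)$; on $\P^1$ this is the relation between height pairings and mutual energy studied in \cite{FRL06,PST12}.

The two measures are mutually singular, but we must separate them by a function whose energy is bounded independently of $A$ and $Y$. Let $v$ be the second coordinate on $Y$, composed with an iterate of $f$ of degree about $D$. Since $A$ is flat, the curvature computation in the Ahlfors--Schwarz lemma bounds the negative part of the Laplacian of $\log\lVert dv\rVert$ by an absolute constant. We can therefore cut off, at bounded cost, the region where $dv$ is small. Outside that region Haar measure is dominated by the pullback of spherical area, and a fixed function on $\P^1$ completes the separation.

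\section{Preliminaries}\label{sec:prelim}

We use adelic line bundles in the sense of \cite{Zha95,YZ17}. Arithmetic intersection numbers are divided by the degree of the ground field, and pullbacks are omitted from the notation when the map is clear.

The bundles $\Lb$ and $\Hb$ are nef. Pullbacks of nef bundles are nef, and their intersection numbers are nonnegative. The height attached to $\Lb$ vanishes on $A_{\tors}$, the height attached to $\Hb$ is $\hh f$, and $f^*\Hb\simeq(\deg f)\Hb$. At a complex place the curvature of $\Lb$ is a translation-invariant K\"ahler form. The curvature of $\Hb$ is the equilibrium measure of the corresponding conjugate of $f$, a probability measure with continuous local potentials. If $f$ is not a Latt\`es map, this measure is singular with respect to Lebesgue measure, by Zdunik's theorem \cite{Zdu90}.

We need two inequalities on a geometrically integral projective variety $X$ of dimension $g$. The first is due to Zhang \cite[Theorem~1.10]{Zha95}. If $\overline N$ is nef, $N$ is ample, and the points of $\overline N$-height at most $\eta$ are Zariski dense in $X$, then
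\begin{equation}\label{eq:zhang}
 \overline N^{\,g+1}\leq(g+1)\,\eta\,N^g.
\end{equation}
The second is the Hodge index theorem of Faltings, Hriljac and Moriwaki, in the form given by Yuan--Zhang \cite[Theorem~1.3]{YZ17}. If $X$ is normal, $\overline N$ is nef, $N$ is big, and $\Mb$ is an integrable adelic $\Q$-line bundle, then
\begin{equation}\label{eq:hodge}
 M\cdot N^{g-1}=0\quad\Longrightarrow\quad
 \Mb^{\,2}\cdot\overline N^{\,g-1}\leq0.
\end{equation}

\begin{lemma}\label{lem:dense}
Let $Y\subset A\times\P^1$ be an irreducible hypersurface of degree $D\geq1$ over $A$. If the points $(Q,z)\in Y$ with $Q\in A_{\tors}$ and $\hh f(z)\leq\eta$ are Zariski dense in $Y$, then $m_f(Y)\leq D\eta$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:zhang} to $t\Lb+\Hb$ on $Y$, with $t$ a positive integer. All terms in the expansion of the left side are nonnegative, so
\[
 t^g\,\Lb^{\,g}\cdot\Hb\cdot Y\leq\eta\,(tL+H)^g\cdot Y.
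\]
Divide by $t^g$ and let $t\to\infty$. The right side tends to $\eta D\,(L^g\cdot A)$.
\end{proof}

We normalize $dd^c$ by $dd^c\log|z|=\delta_0$ on $\C$. The spherical area measure of total mass one is
\[
 \sigma=dd^c\tfrac12\log(1+|z|^2).
\]
For a smooth real function $\psi$ on $\P^1(\C)$, put $\En(\psi)=\int d\psi\wedge d^c\psi$. If $\mu,\mu'$ are probability measures with continuous potentials, write $\mu-\mu'=dd^cG$ and set
\[
 I(\mu,\mu')=-\int G\,d(\mu-\mu').
\]
Averaging $G$ against a smooth approximate identity on $\mathrm{SU}(2)$ gives smooth functions $G_j$ converging uniformly to $G$. The measures $dd^cG_j$ have total variation at most $2$ and converge weakly to $\mu-\mu'$. Hence
\begin{equation}\label{eq:regular}
 \En(G_j)=-\int G_j\,dd^cG_j\longrightarrow I(\mu,\mu').
\end{equation}

\begin{lemma}\label{lem:data}
Let $\mu$ be a probability measure on $\P^1(\C)$ with continuous potentials, singular with respect to $\sigma$. There are a number $b\geq1$, a probability measure $\mu'$ with continuous potentials, and a smooth function $\psi:\P^1(\C)\to[0,1]$ such that
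\begin{equation}\label{eq:data}
 \mu'\leq b\sigma,\qquad I(\mu,\mu')\leq\frac1{192},\qquad
 \int\psi\,d\mu\geq\frac78,\qquad\int\psi\,d\sigma\leq\frac1{640b}.
\end{equation}
If $\mu$ is the Haar measure of the unit circle, we can arrange that $\En(\psi)\leq168960$.
\end{lemma}
\begin{proof}
Averaging $\mu$ as above gives a smooth probability measure $\mu'$ with $\mu-\mu'=dd^cG$ and $|G|\leq1/384$. The first two conditions then hold for some $b$. Choose a compact set of $\mu$-measure at least $7/8$ and of $\sigma$-measure zero. Take $\psi$ equal to one on this set and supported in a small neighbourhood of it.

For the circle, write $z=e^{\ell+i\vartheta}$. For a function of $\ell$ alone we have
\[
 dd^cG=G''(\ell)\,d\ell\,\frac{d\vartheta}{2\pi},
 \qquad\text{and in particular}\qquad
 \sigma=\frac{d\ell}{2\cosh^2\ell}\,\frac{d\vartheta}{2\pi}.
\]
Let $\mu'$ be uniform in $(\ell,\vartheta)$ on $|\ell|\leq a$, where $a=1/32$. Its density with respect to $\sigma$ is at most $\cosh^2(a)/a\leq33$, and
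\[
 I(\mu,\mu')=2\int_0^a\Bigl(\frac{a-\ell}{2a}\Bigr)^2d\ell=\frac a6=\frac1{192}.
\]
Take $b=33$ and $s=1/(640b)$. Choose $\psi(\ell)$ supported in $[-s,s]$, with $\psi(0)=1$ and $|\psi'|\leq2/s$. Then $\int\psi\,d\mu=1$, $\int\psi\,d\sigma\leq s$, and $\En(\psi)\leq8/s=168960$.
\end{proof}

\section{Ramification and the poles of the derivative}\label{sec:ram}

Fix $(A,L)$ and an irreducible hypersurface $Y\subset A\times\P^1$ dominating both factors. Let $D$ be its degree over $A$. For a resolution of singularities $X\to Y$, with $X$ projective, write
\[
 \pi:X\to A,\qquad u:X\to\P^1
\]
for the projections. Let $\Ram$ be the divisor of $\det d\pi$.

\begin{lemma}\label{lem:disc}
On $X$ we have $u^*H\cdot L^{g-1}>0$ and
\[
 \Ram\cdot L^{g-1}\leq(2D-2)\,u^*H\cdot L^{g-1}.
\]
\end{lemma}
\begin{proof}
The hypersurface $Y$ is the divisor of a binary form of degree $D$ whose coefficients are sections of a line bundle $\mathcal N$ on $A$. The fibers of $Y\to\P^1$ are nonzero effective divisors in $|\mathcal N|$. Thus
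\[
 u^*H\cdot L^{g-1}=\mathcal N\cdot L^{g-1}>0,
\]
the second number being computed on $A$. The discriminant of the form is a nonzero section of $\mathcal N^{\otimes(2D-2)}$, equal to $1$ if $D=1$. By the projection formula, it suffices to show that its divisor is at least $\pi_*\Ram$.

Let $\mathcal O$ be the local ring of $A$ at a prime divisor. The form is primitive over $\mathcal O$, since $Y$ is irreducible and dominates $A$. After a constant change of coordinates on $\P^1$, its leading coefficient is a unit. Then $\mathcal O[u]$ is an order in the integral closure $\mathcal O'$ of $\mathcal O$ in $\Qbar(X)$, and its discriminant is that of the form, up to a unit. Moreover $X\times_A\operatorname{Spec}\mathcal O=\operatorname{Spec}\mathcal O'$. The multiplicity of the prime divisor in $\pi_*\Ram$ is therefore the valuation of the discriminant of $\mathcal O'$, which divides the discriminant of $\mathcal O[u]$.
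\end{proof}

Now fix $\Phi\in\Qbar(z)$ of degree $q\geq2D$, and put
\[
 v=\Phi\circ u,\qquad \delta=v^*H\cdot L^{g-1}=q\,u^*H\cdot L^{g-1}.
\]
A basis $\partial_1,\ldots,\partial_g$ of invariant vector fields on $A$ lifts to rational vector fields on $X$. The derivatives $\partial_iv$ are rational sections of $v^*T_{\P^1}$, not all zero.

\begin{lemma}\label{lem:model}
We can choose $X$ so that there are effective divisors $Z,P$ on $X$ with the following properties.
\begin{enumerate}
\item The supports of $Z$ and $P$ are disjoint.
\item Near every point of $X$,
\begin{equation}\label{eq:local}
 (\partial_1v,\ldots,\partial_gv)=\frac{\zeta}{\varpi}\,(a_1,\ldots,a_g)\,\mathbf e,
\end{equation}
where $\zeta,\varpi$ are equations of $Z,P$, the $a_i$ are regular functions without a common zero, and $\mathbf e$ is a frame of $v^*T_{\P^1}$.
\item $P\cdot L^{g-1}\leq\delta$.
\end{enumerate}
\end{lemma}
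\begin{proof}
Principalize the fractional ideal defined by the $\partial_iv$. This gives (2) for some effective $Z$ and $P$. Next principalize the ideal $\mathcal O_X(-Z)+\mathcal O_X(-P)$, and subtract the resulting divisor from the pullbacks of $Z$ and $P$. This preserves (2) and gives (1). By Cramer's rule, the poles of the lifted vector fields are bounded by $\Ram$. Hence $P\leq\Ram$, and (3) follows from Lemma~\ref{lem:disc}, because $L$ is nef and $q\geq2D$.
\end{proof}

These properties are unaffected by a linear change of the basis $\partial_1,\ldots,\partial_g$, also after extending scalars to $\C$.

\section{Separating the two measures}\label{sec:arch}

Keep $X$, $v$, $Z$ and $P$ as in Lemma~\ref{lem:model}, and fix an embedding $\Qbar\hookrightarrow\C$. In this section $X$ denotes the resulting compact complex manifold. Let $\omega$ be the pullback to $X$ of the curvature form of $\Lb$, and put
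\[
 \Omega=\frac{\omega^{g-1}}{\delta},\qquad
 \nu=\frac{\omega^g}{\int_X\omega^g},\qquad
 \En(\varphi)=\int_Xd\varphi\wedge d^c\varphi\wedge\Omega.
\]
The form $\Omega$ is closed and semipositive, so $\En$ is a nonnegative quadratic form on smooth real functions.

For a probability measure $\mu$ on $\P^1(\C)$ with continuous potentials, let
\[
 \lambda_\mu=v^*\mu\wedge\Omega.
\]
The integral of $\Omega$ over a smooth fiber of $v$ is one. Integration along the fibers gives, for every smooth function $\psi$ on $\P^1(\C)$,
\begin{equation}\label{eq:fiber}
 \int_X(\psi\circ v)\,d\lambda_\mu=\int\psi\,d\mu,
 \qquad \En(\psi\circ v)=\En(\psi).
\end{equation}
For nonsmooth $\mu$, the first identity follows by uniform approximation of the potentials. In particular $\lambda_\mu$ is a probability measure.

\begin{lemma}\label{lem:cs}
If $\mu,\mu'$ are probability measures with continuous potentials and $\chi$ is a smooth real function on $X$, then
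\[
 \Bigl(\int_X\chi\,d(\lambda_\mu-\lambda_{\mu'})\Bigr)^2\leq\En(\chi)\,I(\mu,\mu').
\]
\end{lemma}
\begin{proof}
With $G_j$ as in \eqref{eq:regular}, the integral is the limit of
\[
 \int_X(G_j\circ v)\,dd^c\chi\wedge\Omega
 =-\int_Xd(G_j\circ v)\wedge d^c\chi\wedge\Omega.
\]
Apply the Cauchy--Schwarz inequality, then \eqref{eq:fiber} and \eqref{eq:regular}.
\end{proof}

Define a function $J$ on the complement of $\Ram$ by
\begin{equation}\label{eq:J}
 \lambda_\sigma=J\,\nu.
\end{equation}
Neither measure charges $\Ram$, so \eqref{eq:J} is an identity of measures on $X$. The next lemma is where we use that $A$ is flat. Its bound depends neither on $\varepsilon$ nor on $g$.

\begin{lemma}\label{lem:cutoff}
The function $J$ extends to a continuous map $X\to[0,\infty]$. For every $\varepsilon>0$ there is a smooth function $\chi:X\to[0,1]$ such that
\[
 \chi=0\ \text{ where }J\leq\varepsilon,\qquad
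 \chi=1\ \text{ where }J\geq10\varepsilon,\qquad
 \En(\chi)\leq3.
\]
\end{lemma}
\begin{proof}
Choose the invariant vector fields $\partial_i$ orthonormal for the curvature form of $\Lb$. Then $J$ is a positive constant times $\sum_i\lVert\partial_iv\rVert^2$, where $T_{\P^1}$ has the spherical metric. The curvature of this metric is $2\sigma$. Put $w=\frac12\log(J/\varepsilon)$. By \eqref{eq:local}, we have locally
\[
 w=\log|\zeta|-\log|\varpi|+\tfrac12\log\sum_i|a_i|^2
   +\log\lVert\mathbf e\rVert+\text{constant}.
\]
So $w$ is smooth outside $Z\cup P$, tends to $-\infty$ along $Z$, and tends to $+\infty$ along $P$. The third term is plurisubharmonic. The Poincar\'e--Lelong formula therefore gives the inequality of currents
\begin{equation}\label{eq:curvature}
 dd^cw\geq-[P]-2v^*\sigma.
\end{equation}

Since $\frac12\log10>1$, there is a smooth $\theta:\R\to[0,1]$ with $0\leq\theta'\leq1$ that vanishes on $(-\infty,0]$ and equals one on $[\frac12\log10,\infty)$. Put $\chi=\theta(w)$. This function is locally constant near $Z\cup P$, hence smooth on $X$, and it has the first two properties. Using $(\theta')^2\leq\theta'$ and Stokes' theorem, we get
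\[
 \En(\chi)\leq\int_Xdw\wedge d^c\chi\wedge\Omega
 =-\int_Xw\,dd^c\chi\wedge\Omega
 =-\langle dd^cw,\chi\Omega\rangle.
\]
By \eqref{eq:curvature} and Lemma~\ref{lem:model}(3), the last quantity is at most
\[
 \int_P\Omega+2\int_Xv^*\sigma\wedge\Omega
 =\frac{P\cdot L^{g-1}}{\delta}+2\leq3.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:test}
Let $\mu$ and $\psi$ be as in Lemma~\ref{lem:data}. There is a smooth real function $\varphi$ on $X$ such that
\[
 2\int_X\varphi\,d(\lambda_\mu-\nu)-\En(\varphi)\geq\frac1{8(3+\En(\psi))}.
\]
\end{proposition}
\begin{proof}
Let $b$ and $\mu'$ be as in \eqref{eq:data}. Take $\chi$ from Lemma~\ref{lem:cutoff} with $\varepsilon=1/(80b)$, and put
\[
 \varphi_0=\chi\cdot(\psi\circ v).
\]
We have $\lambda_{\mu'}\leq b\lambda_\sigma=bJ\nu$, and $J\leq10\varepsilon$ wherever $\chi\neq1$. Thus
\[
 \int_X(1-\chi)\,d\lambda_{\mu'}\leq10b\varepsilon=\frac18.
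\]
By Lemma~\ref{lem:cs}, replacing $\mu'$ with $\mu$ changes this integral by at most $(3/192)^{1/2}=1/8$. Since $\varphi_0\geq\psi\circ v-(1-\chi)$, equation \eqref{eq:fiber} yields
\begin{equation}\label{eq:large}
 \int_X\varphi_0\,d\lambda_\mu\geq\frac78-\frac14=\frac58.
\end{equation}
On the other hand $\chi\leq J/\varepsilon$, so
\begin{equation}\label{eq:small}
 \int_X\varphi_0\,d\nu\leq\frac1\varepsilon\int_X(\psi\circ v)\,d\lambda_\sigma
 =\frac1\varepsilon\int\psi\,d\sigma\leq\frac18.
\end{equation}
Finally, $\chi$ and $\psi$ take values in $[0,1]$, so the product rule gives
\[
 \En(\varphi_0)\leq2\En(\chi)+2\En(\psi)\leq B,\qquad B:=2(3+\En(\psi)).
\]
Take $\varphi=\varphi_0/(2B)$. By \eqref{eq:large} and \eqref{eq:small}, the expression in the statement is at least $1/(2B)-1/(4B)=1/(4B)$.
\end{proof}

\section{Small values on abelian varieties}\label{sec:proofs}
We now prove Theorem~\ref{thm:lehmer} and deduce Theorem~\ref{thm:main} from it.

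\begin{proof}[Proof of Theorem~\ref{thm:lehmer}]
The map $f$ has finitely many conjugates in $\C(z)$, and none is a Latt\`es map. Apply Lemma~\ref{lem:data} to each of their equilibrium measures, and let $T_f$ be the largest of the resulting numbers $3+\En(\psi)$. It depends only on $f$.

Let $D$ be the degree of $Y$ over $A$. Let $\Phi$ be an iterate of $f$ whose degree $q$ satisfies
\[
 2D\leq q<2D\deg f.
\]
For $f=z^2$ take instead $\Phi=z^{2D}$, so that $q=2D$. In both cases $\Phi^*\Hb\simeq q\Hb$. Construct $X$ and $v$ as in Section~\ref{sec:ram}. From now on all intersection numbers are taken on $X$, where $L$ is big and $L^g=D\,(L^g\cdot A)$. By \eqref{eq:mahler},
\begin{equation}\label{eq:scale}
 \frac{\Lb^{\,g}\cdot v^*\Hb}{L^g}=\frac qD\,m_f(Y).
\end{equation}

Let $F$ be a totally imaginary number field over which all these data are defined. Let $\mathcal T$ contain one embedding $F\hookrightarrow\C$ for each archimedean place. For $\tau\in\mathcal T$, let $\mu_\tau$ be the equilibrium measure of $f^\tau$, and let $\varphi_\tau$ be the function on $X_\tau(\C)$ given by Proposition~\ref{prop:test}. Let $\mathcal O(\varphi)$ be the trivial bundle with $\lVert1\rVert_\tau=e^{-\varphi_\tau}$ and with the trivial metric at the finite places. Put
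\[
 \kappa=\frac{\delta}{L^g},\qquad
 \Mb=v^*\Hb-\kappa\Lb+\mathcal O(\varphi).
\]
Then $\Mb$ is integrable and $M\cdot L^{g-1}=0$, so $\Mb^{\,2}\cdot\Lb^{\,g-1}\leq0$ by \eqref{eq:hodge}.

Expand this product. The terms $(v^*\Hb)^2\cdot\Lb^{\,g-1}$ and $\kappa^2\Lb^{\,g+1}$ are nonnegative, and we discard them. At the place $\tau$, the terms involving $\varphi$ are
\[
 2\int\varphi_\tau\,(v^*\mu_\tau-\kappa\omega)\wedge\omega^{g-1}
 +\int\varphi_\tau\,dd^c\varphi_\tau\wedge\omega^{g-1}
 =\delta\Bigl(2\int\varphi_\tau\,d(\lambda_{\mu_\tau}-\nu)-\En(\varphi_\tau)\Bigr).
\]
This is at least $\delta/(8T_f)$. The archimedean places have weights $2/[F:\Q]$, which add up to one. We obtain
\[
 2\kappa\,\Lb^{\,g}\cdot v^*\Hb\geq\frac{\delta}{8T_f}.
\]
Together with \eqref{eq:scale}, this gives
\[
 m_f(Y)\geq\frac Dq\cdot\frac1{16T_f}>\frac1{32\,T_f\deg f}.
\]
For $f=z^2$ we have $D/q=1/2$ and $T_f\leq168963$. Hence $m_f(Y)\geq1/5406816>10^{-7}$.
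\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c_f$ from Theorem~\ref{thm:lehmer}; the first assertion is the case $f=z^2$. Suppose that there are distinct points $z_n\in\Sigma(\mathbf s)$, $n\geq1$, with $\hh f(z_n)<c_f/D$. Let $Q_n$ be corresponding torsion points.

Choose a minimal closed subset $Y\subseteq A\times\P^1$ containing infinitely many pairs $(Q_n,z_n)$, and discard the other pairs. Then $Y$ is irreducible and the pairs are dense in it. It dominates $\P^1$, because the $z_n$ are distinct. Its image $A'$ in $A$ is irreducible and has a dense set of torsion points. By Raynaud's theorem \cite{Ray83}, $A'$ is a torsion translate of an abelian subvariety. Translating, we may assume that it is an abelian subvariety.

The sections $s_i$ do not all vanish on $A'$, and the binary form they define vanishes on $Y$. Hence $Y\to A'$ is generically finite, of some degree $D'\leq D$. In particular $\dim A'=\dim Y\geq1$, and $Y$ is a hypersurface of $A'\times\P^1$ dominating both factors. Lemma~\ref{lem:dense} gives
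\[
 m_f(Y)\leq D'c_f/D\leq c_f,
\]
which contradicts Theorem~\ref{thm:lehmer}.
\end{proof}

\section{Counting small values on elliptic curves}\label{sec:count}
It remains to prove Theorem~\ref{thm:count}. Fix a Weierstrass equation for $E$, with coordinates $x,y$. The constants $C_1,C_2,\ldots$ depend only on this equation.

Write $h_2$ for the projective height with Euclidean norms at the archimedean places. For a subspace $S\subseteq\Qbar^N$, let $h_2(S)$ be the height of its Pl\"ucker coordinates. If $S$ is defined by independent linear forms, then $h_2(S)$ is at most the sum of their heights. We use Zhang's absolute Siegel lemma \cite[Lemme~4.7]{DP99}: if $\dim S=r\geq1$, then $S$ contains a nonzero vector $\mathbf a$ with
\begin{equation}\label{eq:siegel}
 h_2(\mathbf a)\leq\frac{h_2(S)}r+\frac12\log r+1.
\end{equation}
The following functions are an instance of the bases built from iterates that Baker uses in \cite{Bak06}.

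\begin{lemma}\label{lem:basis}
Let $j\geq1$ and $M=2\cdot4^j$. There are an effective divisor $\Delta$ of degree $M+1$, supported on $E[2^{j-1}]$, and linearly independent $\theta_1,\ldots,\theta_M\in H^0(E,\Delta)$ such that
\[
 h_2\bigl(\theta_1(Q),\ldots,\theta_M(Q)\bigr)\leq C_1j
 \qquad(Q\in E_{\tors}\setminus E[2^{j-1}]).
\]
\end{lemma}
\begin{proof}
Put $x_i=x\circ[2^i]$, and take the $M$ functions
\[
 y^e\,x_0^{e_0}\cdots x_{j-1}^{e_{j-1}},
 \qquad 0\leq e\leq1,\quad0\leq e_i\leq3.
\]
Since $[\Qbar(x_i):\Qbar(x_{i+1})]=4$, they form a basis of $\Qbar(E)$ over $\Qbar(x_j)$. Their poles are bounded by
\[
 \Delta=3(O)+6\sum_{i<j}[2^i]^*(O),
\]
which has degree $M+1$. The height bound holds because $h(x)$ and $h(y)$ are bounded on the nonzero torsion points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $\eta=10^{-8}$, and note that $n\geq2$. Let $k\geq1$ be an integer, and suppose that more than $64kn$ torsion points satisfy $h(R(Q))<\eta$. We will show that $k\leq C_6\log n$, which proves the theorem.

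Choose $j\geq1$ minimal with $M=2\cdot4^j\geq2kn+2$. Then $M\leq16kn$. Let $W$ be the span of the functions in Lemma~\ref{lem:basis}; it is a hyperplane in $H^0(E,\Delta)$. Use these functions to identify $W^2$ with $\Qbar^{2M}$, and consider
\[
 S=\{(U,V)\in W^2:U=R^kV\}.
\]
Let $\Delta_R$ be the polar divisor of $R$. If $V\in H^0(E,\Delta-k\Delta_R)$, then both $V$ and $R^kV$ lie in $H^0(E,\Delta)$. Requiring them to lie in $W$ imposes at most two conditions. Riemann--Roch therefore gives
\begin{equation}\label{eq:dim}
 \dim S\geq M-kn-1\geq M/2.
\end{equation}

Discard from our torsion points those in $E[2^{j-1}]$ and the poles of $R$. More than $2M$ points remain. For $(U,V)\in W^2$, the function $U-R^kV$ has at most $M+1+kn\leq2M$ poles, counted with multiplicity. Thus $S$ is defined by the equations
\[
 U(Q)-R(Q)^kV(Q)=0
\]
at the remaining points. Each equation has height at most $k\eta+C_2j$, and at most $2M$ of them are independent. Hence $h_2(S)\leq2M(k\eta+C_2j)$. By \eqref{eq:siegel} and \eqref{eq:dim}, there is a nonzero pair $(U,V)\in S$ whose coefficient vector has height at most $4k\eta+C_3j$.

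We have $V\neq0$ and $R^k=U/V$. Applying Lemma~\ref{lem:basis} once more, we get
\[
 k\,h(R(Q))=h\bigl([U(Q):V(Q)]\bigr)\leq4k\eta+C_4j
\]
for all but finitely many $Q\in E_{\tors}$. These points give infinitely many values of $R$. By Theorem~\ref{thm:main} with $D=1$, one of them has height at least $10^{-7}$. Consequently
\[
 6\cdot10^{-8}\,k\leq C_4j\leq C_5\log(kn).
\]
Since $n\geq2$, this implies $k\leq C_6\log n$.
\end{proof}

\end{document}
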